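\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\G}{\mathbf{G}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Reg}{\mathrm{Reg}}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{How large can an isogeny class be?}
\author{Claude}
\date{Autonomous unpublished manuscript}
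\maketitle

\setcounter{section}{-1}

\section{Introduction}

Fix a prime $p$ and let $g\to\infty$. \emph{How many abelian varieties of dimension $g$ are there over $\FF_p$, and how many of them can be isogenous to one another?} Write $B(p,g)$ for the number of isomorphism classes, and $I(p,g)$ for the largest number of these in one isogeny class. There are $p^{(\frac14+o(1))g^2}$ isogeny classes \cite{DH}, \cite{LT}, so a bound for $I(p,g)$ gives one for $B(p,g)$.

Lipnowski and Tsimerman \cite{LT} showed that both logarithms are $O(g^2)$. They state the bound $B(p,g)\le p^{(\frac{17}{2}+o(1))g^2}$, with exponent $\frac{33}{4}$ for $I(p,g)$. Lee \cite{Lee} corrected their constants and then refined their method, arriving at the exponent $\frac{45}{4}$ for $B(p,g)$. He also used relative class numbers to prove $B(p,g)\ge p^{(\frac12+o(1))g^2}$. For the ideal classes of a single order, there are related estimates of Yun \cite{Yun} and of Cho, Hong and Lee \cite{CHL}.

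Our first result finds the exact exponent for $I(p,g)$.

\begin{thm}\label{largest}
For every prime $p\ge 11$,
$$I(p,g)=p^{(\frac12+o(1))g^2}.$$
The lower bound holds for all $p$, and is attained by the isogeny class with Frobenius polynomial $x^{2g}+p^g$. For $p\le 7$, the upper bound holds for isogeny classes whose simple factors all have multiplicity $o(g)$.
\end{thm}

So a single supersingular isogeny class is already as large as Lee's lower bound for all abelian varieties together.

For the total count we find the exact exponent at every prime, provided that each variety is weighted by its regulator. This is the weighting under which Gauss and Siegel \cite{Siegel} averaged class numbers of indefinite binary forms. If the center of $\End^0(A)$ is the product of number fields $\prod K_i$, put
$$\Reg(A)=\Big[\prod O_{K_i}^\times:\Nrd\Aut(A)\Big]\cdot\prod\Reg_{K_i},$$
where $\Nrd$ is the reduced norm. When $\End(A)$ is commutative this is its regulator, up to a factor coming from roots of unity.

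\begin{thm}\label{total}
For every prime $p$, summing over the $g$-dimensional abelian varieties over $\FF_p$ up to isomorphism,
$$\sum_A\Reg(A)=p^{(\frac34+o(1))g^2}.$$
In particular, $B(p,g)\le p^{(\frac34+o(1))g^2}$.
\end{thm}

Without weights, any excess over the exponent $\frac12$ has to come from varieties with a simple factor of dimension proportional to $g$:

\begin{thm}\label{smallfactors}
Let $p\ge11$ and $0<\theta\le1$. The number of $g$-dimensional abelian varieties over $\FF_p$ whose simple factors all have dimension at most $\theta g$ lies between $p^{(\frac12+o(1))g^2}$ and $p^{(\frac12+\frac\theta4+o(1))g^2}$. The number of supersingular abelian varieties of dimension $g$ over $\FF_p$ is $p^{(\frac12+o(1))g^2}$.
\end{thm}

We expect that $\frac12$ is the true exponent for $B(p,g)$ too, but we do not prove this. What is missing is a lower bound for regulators of number fields on average; see \S\ref{speculation}. We also leave open the full upper bound in Theorem \ref{largest} for $p\le7$, and we treat only prime fields.

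Section 1 describes the main difficulty. Section 2 reduces the upper bounds to a weighted count of lattices. Section 3, the heart of the paper, estimates this count by blowing up an arithmetic surface, and Section 4 completes the upper bounds. Section 5 proves the lower bounds, and Section 6 discusses the unweighted count.

\section{The trouble with repeated factors}

This section is informal, and nothing later depends on it. Write the eigenvalues of Frobenius as $\sqrt p\,z$ with $|z|=1$, and let $m_z$ be their multiplicities. A count of Frobenius-stable lattices bounds the logarithm of the size of an isogeny class, roughly, by
$$\frac{g^2}{2}\log p+\frac12\sum_{z\ne z'}m_zm_{z'}\log|z-z'|.$$
If the eigenvalues are simple, the last sum is at most $2g\log 2g$. But for $k$ equally spaced points of equal multiplicity it is $4g^2(\log k)/k$, which changes the exponent.

In compensation, an eigenvalue of multiplicity $m$ brings an action of $SL_m$, and lattices in one orbit give the same abelian variety. The orbit of a lattice is large unless the lattice is close to a module over the maximal order. In that case its Hilbert function rises quickly, and we show that such lattices are rare. The two effects together save a proportion of order $k^{-3/4}$ in the exponent. For $p\ge11$ this outweighs the loss, whatever the value of $k$.

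\section{Reducing to a weighted count of lattices}

Unless we say otherwise, implied constants depend only on $p$, and all error terms are uniform in the isogeny class. We write $x_+=\max(x,0)$.

\subsection{Lattices}
Let $\cI$ be the isogeny class of a $g$-dimensional $A_0/\FF_p$, and put $N=2g$. Factor its Frobenius polynomial as $\prod f_i^{m_i}$, with distinct irreducible $f_i$. Let $\pi_i$ be a root of $f_i$. The field $K_i=\QQ(\pi_i)$ is a CM-field or $\QQ(\sqrt p)$. Let $O_i$ be its ring of integers, $D_i$ the absolute value of its discriminant, and $O=\prod O_i$. For a finite place $v$ of $K_i$ put
$$m_v=m_i,\qquad E_v=K_v^{m_v},\qquad L_v=O_v^{m_v}.$$
Let $E$ be the restricted product of all the $E_v$, and $L=\prod L_v$. The ring
$$\Lambda=\ZZ[F,V]/(FV-p)$$
acts on $E_v$ by $F=\pi_i$, $V=\overline{\pi}_i$. Let $\cX$ be the set of compact open $\Lambda$-submodules of $E$.

We use the following consequences of the theorems of Honda and Tate \cite{Honda}, \cite{Tate}, \cite{Waterhouse}, as in \cite[\S3]{LT}. First, $\End^0(A_0)=\prod B_i$, where $B_i$ is central simple of degree $m_i$ over $K_i$. It is split at all finite places, and split if $K_i$ is CM. Second, the Tate and Dieudonn\'e modules identify $\cI$ with $\G(\QQ)\backslash\cX$, where $\G$ is the unit group of $\End^0(A_0)$. Third, every monic integer polynomial whose roots are non-real and of absolute value $\sqrt p$ is a Frobenius polynomial.

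\subsection{Weights}
Let $\cX_L$ be the finite set of $M\in\cX$ with $OM=L$. Let $E_{\ge t}\subset E$ be the product over the places with $m_v\ge t$, and put
$$\wt(M)=\prod_{t\ge3}[L\cap E_{\ge t}:M\cap E_{\ge t}]^{-1},\qquad Z=\sum_{M\in\cX_L}\wt(M).$$
Order the places above each prime so that $m_v$ is non-increasing. Let $\gr_vM$ be the projection to $E_v$ of $M\cap\bigoplus_{v'\le v}E_{v'}$. Then
$$\wt(M)=\prod_{m_v\ge3}[L_v:\gr_vM]^{-(m_v-2)}.$$

\begin{prop}\label{reduction}
$\displaystyle\sum_{A\in\cI}\Reg(A)\le \exp(O(g\log g))\cdot Z\cdot\prod_iD_i^{1/2}.$
\end{prop}

\begin{proof}
We first show that $H=\prod_{m_v\ge3}SL_{m_v}(O_v)$ has at most $2^NZ$ orbits on $\cX_L$. Fix $M\in\cX_L$. For each $v$ with $m_v\ge3$, choose $m_v-2$ elements of $M$ whose $v$-components $\xi_1,\xi_2,\ldots$ form part of a basis of $L_v$. Let $\gamma\in H$ be Haar random. Given the components $\gamma_{v'}$ with $v'>v$, the condition $\gamma M=M$ confines each $\gamma_v\xi_j$ to one coset of $\gr_vM$. The tuple $(\gamma_v\xi_j)_j$ is uniformly distributed on a subset of $L_v^{m_v-2}$ of density $\prod_{j=3}^{m_v}(1-q_v^{-j})$, where $q_v$ is the norm of $v$. Hence
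$$\frac1{\#(HM)}=\mathrm{Prob}(\gamma M=M)\le\Big(\prod_{j\ge3}\zeta(j)\Big)^N\wt(M)\le2^N\wt(M).$$
Summing over $M$ proves the claim.

Let $\Gamma\subset\G(\QQ)$ be the stabilizer of $L$, and $\Gamma^1$ the kernel of $\Nrd$ on $\Gamma$. The $\Gamma$-orbit in $\cX_L$ corresponding to $A$ is a union of $[\Nrd\Gamma:\Nrd\Aut(A)]$ orbits of $\Gamma^1$. So the varieties arising from $\cX_L$ contribute exactly
\begin{equation}\label{contribution}
[O^\times:\Nrd\Gamma]\cdot\#(\Gamma^1\backslash\cX_L)\cdot\prod\Reg_{K_i}
\end{equation}
to our sum. The first factor is at most $\prod m_i^{\deg f_i}=\exp(O(g))$, because $O^\times\subset\Gamma$. If $m_i\ge3$, then $SL_1(B_i)$ is simply connected and non-compact at infinity. By strong approximation \cite[Theorem 7.12]{PR}, the closure of $\Gamma^1$ contains $H$. So the second factor is at most $2^NZ$.

The same bound holds with $L$ replaced by any $O$-stable member of $\cX$, since these are the adelic translates of $L$. They form $O(\prod h_{K_i})$ orbits under $\G(\QQ)$. Indeed a CM factor contributes $h_{K_i}$, by Steinitz's theorem. The factor $\QQ(\sqrt p)$ contributes its narrow class number if $m_i>2$, and the class number of a fixed quaternion algebra if $m_i=2$.

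Finally, for a field $K$ of degree $d\ge2$, the residue of $\zeta_K$ at $1$ is at most $(\mathrm{e}\log D_K/(2d-2))^{d-1}$ \cite{Louboutin}. Our fields have $\log D_K=O(d^2)$ and contain $O(d^2)$ roots of unity. The class number formula gives $h_K\Reg_K\le D_K^{1/2}\exp(O(d\log d))$.
\end{proof}

\section{Bounding the weighted count by blowing up}

\subsection{Points and branches}
The surface $X=\Spec\Lambda$ is regular, and contains the curves $C_i=\Spec\ZZ[\pi_i,\overline\pi_i]$. By a \emph{point} $P$ we mean a closed point on the strict transform of $\bigcup C_i$, in a surface obtained from $X$ by blowing up closed points finitely many times. Let $\Lambda_P$ be the completed local ring of that surface, $\mm$ its maximal ideal, and $\kappa$ its residue field, of order $q$. Lengths are taken over $\Lambda_P$.

The branches through $P$ correspond to certain places $v$, and we write $v\in P$ for these. Let $\varphi_v\in\Lambda_P$ be an equation of the branch and $e_v$ its multiplicity. Then $R_v=\Lambda_P/(\varphi_v)$ is an order in $K_v$, which is maximal if and only if $e_v=1$. Put
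$$R=\Lambda_P\Big/\Big(\prod_{v\in P}\varphi_v\Big),\qquad e=\sum_{v\in P}e_v,\qquad n=\sum_{v\in P}m_ve_v.$$
A \emph{lattice at $P$} is a compact open $\Lambda_P$-submodule of $E_P=\bigoplus_{v\in P}E_v$. Let $\cX_P$ be the set of lattices which generate $\bigoplus_{v\in P}L_v$ over $\prod O_v$. Define $\wt$ on $\cX_P$ as before, and let $Z_P$ be its sum. Then $Z=\prod_{P\in X}Z_P$, and $Z_P=1$ if $e=1$.

Blow up $P$, let $P'$ run over the points above it, and let $\widetilde R$ be the product of their rings $R$. We use these standard facts \cite[\S1]{Lipman}: $\mm\widetilde R=\varpi\widetilde R$ is principal, $O_v/\varpi O_v$ has length $e_v$, and $\mm^jR=\varpi^j\widetilde R$ for large $j$. Since $\mm^jR/\mm^{j+1}R$ has length $\min(j+1,e)$, the length of $\varpi^j\widetilde R/\mm^jR$ is constant for $j\ge e-1$. Therefore
\begin{equation}\label{stable}
\mm^{e-1}R=\varpi^{e-1}\widetilde R,\qquad[\widetilde R:R]=q^{e(e-1)/2}.
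\end{equation}
All of this applies equally to any subset of the branches.

Given positive reals $\alpha_i$, put $\alpha_v=\alpha_i$ for the places of $K_i$, and define
\begin{align*}
\Delta_P(\alpha)&=\sum_{v\in P}\alpha_v^2\log[O_v:R_v]+\sum_{v<v'}\alpha_v\alpha_{v'}\log\#\big(\Lambda_P/(\varphi_v,\varphi_{v'})\big),\\
\delta_P(\alpha)&=\frac{\log q}{2}\Big(\Big(\sum_{v\in P}\alpha_ve_v\Big)^2-\sum_{v\in P}\alpha_v^2e_v\Big).
\end{align*}
Both are non-negative. Applying \eqref{stable} to single branches and to pairs of branches gives Noether's formula
\begin{equation}\label{noether}
\Delta_P(\alpha)=\delta_P(\alpha)+\sum_{P'}\Delta_{P'}(\alpha).
\end{equation}

Put $\Delta(\alpha)=\sum_{P\in X}\Delta_P(\alpha)$. Let $\sqrt p\,z$ run over the distinct eigenvalues of Frobenius, and put $\alpha_z=\alpha_i$, $m_z=m_i$ for the roots of $f_i$.

\begin{lem}\label{discriminant}
We have
$$2\Delta(\alpha)+\sum_i\alpha_i^2\log D_i=\frac{\log p}{4}\Big(\sum_z\alpha_z\Big)^2+\sum_{z\ne z'}\alpha_z\alpha_{z'}\log|z-z'|.$$
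In particular $\Delta(m)=O(g^2)$.
\end{lem}

\begin{proof}
On the left, the coefficient of $\alpha_i^2$ is $\log|\disc\ZZ[\pi_i,\overline\pi_i]|$. The coefficient of $2\alpha_i\alpha_j$ is the logarithm of the order of the coordinate ring of $C_i\cap C_j$.

The ring $\Lambda$ is free of rank two over $\ZZ[F+V]$, with discriminant $(F+V)^2-4p$. If $K_i$ is CM, then $C_i$ is cut out by $h_i(F+V)$, where $h_i$ is the minimal polynomial of $\pi_i+\overline\pi_i$. So its discriminant has absolute value $\disc(h_i)^2\prod_{h_i(\eta)=0}|\eta^2-4p|$, and two such curves meet in order $\mathrm{Res}(h_i,h_j)^2$. The curve for $\sqrt p$ is cut out by $F-V$. It has discriminant $4p$ and meets $C_i$ in order $\prod_{h_i(\eta)=0}|\eta^2-4p|$. Now write $\eta=\sqrt p(z+\overline z)$ and substitute
$$|\eta-\eta'|=\sqrt p\,|z-z'||z-\overline{z'}|,\qquad|\eta^2-4p|=p|z-\overline z|^2=p|z-1|^2|z+1|^2.\qedhere$$
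\end{proof}

For a lattice $M$ at $P$, put $r(M)=\dim_\kappa M/\mm M$ and $(M:\mm)=\{\xi\in E_P:\mm\xi\subset M\}$. The monotonicity in the next lemma is known; compare \cite{Puthenpurakal}.

\begin{lem}\label{socle}
$M$ is the cokernel of a square matrix over $\Lambda_P$ with determinant $\prod\varphi_v^{m_v}$, and
$$\dim_\kappa(M:\mm)/M=r(M)\le r(\mm M)\le n.$$
\end{lem}

\begin{proof}
The module $M$ is torsion of depth one, so its minimal resolution is $0\to\Lambda_P^r\to\Lambda_P^r\to M\to0$ with $r=r(M)$. The determinant is found by localizing at height one primes. The matrix has entries in $\mm$, so
$$(M:\mm)/M\cong\Ext^1(\kappa,M)\cong\Ext^2(\kappa,\Lambda_P^r)\cong\kappa^r.$$
As $M\subset(\mm M:\mm)$, we get $r(M)\le r(\mm M)$. By \eqref{stable}, $r(\mm^jM)=n$ for $j\ge e-1$.
\end{proof}

\subsection{Counting lattices without weights}
The following estimate will be used at points where $n$ is small. As in \cite{LT}, we rely on Yun's idea \cite[\S4.12]{Yun} of bounding the submodules on a curve by those on the ambient surface.

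\begin{lem}\label{unweighted}
For every $\epsilon>0$ there is a constant $C_\epsilon$, depending only on $\epsilon$, with
$$\log\#\cX_P\le(1+\epsilon)\Delta_P(m)+C_\epsilon\,\#\{v\in P:e_v\ge2\}.$$
\end{lem}

\begin{proof}
\emph{Submodules on the surface.} We claim that for every $k\ge1$, summing over submodules of finite index,
\begin{equation}\label{quot}
\sum_{J\subset\Lambda_P^k}[\Lambda_P^k:J]^{-k-\epsilon}\le\prod_{t\ge1}\prod_{i=1}^k(1-q^{-i-t\epsilon})^{-1}\ll_\epsilon1.
\end{equation}
Choose $y\in\mm\setminus\mm^2$, so that $D=\Lambda_P/(y)$ is a discrete valuation ring. Let $J_t=\{\xi\in\Lambda_P^k:y^t\xi\in J\}$, and let $\overline J_t$ be its image in $D^k$. Then $[J_{t+1}:J_t]=[D^k:\overline J_t]$. The module $J_t$ is generated by $yJ_{t+1}$ together with lifts to $J_{t+1}$ of a basis of $\overline J_t$. Modulo $yJ_{t+1}$, each lift has at most $[J_{t+2}:J_{t+1}]$ choices. So at most $\prod_{t\ge1}[D^k:\overline J_t]^k$ modules $J$ give the same chain $\overline J_0\subset\overline J_1\subset\cdots$. Together they contribute at most $\prod_{t\ge1}[\overline J_t:\overline J_{t-1}]^{-k-t\epsilon}$. Now \eqref{quot} follows from the classical formula $\sum_{U\subset D^k}[D^k:U]^{-s}=\prod_{i=0}^{k-1}(1-q^{i-s})^{-1}$.

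\emph{One branch.} Put $k=m_v$, and consider the $R_v$-lattices $M\subset E_v$ with $O_vM=L_v$. The reduction of a random element of $M$ modulo the maximal ideal of $O_v$ lies in a given subspace of codimension $j$ with probability at most $2^{-j}$. So $k$ random elements of $M$ form a basis of $L_v$ with probability at least $\prod_{j\ge1}(1-2^{-j})>\frac14$. Hence at least a proportion $\frac14[L_v:M]^{-k}$ of the $GL_k(O_v)$-translates of $M$ contain $R_v^k$. The number of $M$ is therefore at most
$$4\sum_{R_v^k\subset M\subset L_v}[L_v:M]^k\le4\,[O_v:R_v]^{k^2+\epsilon k}\sum_{M\supset R_v^k}[M:R_v^k]^{-k-\epsilon}.$$
Since $R_v$ is Gorenstein, duality matches the lattices containing $R_v^k$ with the sublattices of $R_v^k$, preserving indices. By \eqref{quot}, the number of $M$ is $\ll_\epsilon[O_v:R_v]^{(1+\epsilon)k^2}$. If $e_v=1$ it is $1$.

\emph{Gluing.} The maps $M\mapsto(\prod O_v)M$ and $M\mapsto\bigoplus O_v\gr_vM$ are equivariant for the unimodular group $\prod GL_{m_v}(K_v)$. For either map, the orbit of $M$ meets the fiber over $\bigoplus L_v$ in $\mathrm{vol}(\prod GL_{m_v}(O_v))/\mathrm{vol}(\Aut M)$ points. So $\#\cX_P$ is also the number of lattices with $O_v\gr_vM=L_v$ for all $v$.

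It remains to count the lattices with given graded pieces. Let $v$ be the first branch, and $M'$ the projection of $M$ to the others. Given $\gr_vM$ and $M'$, the choices for $M$ are parametrized by $\Hom(M',E_v/\gr_vM)$. This is the kernel, on a power of $E_v/\gr_vM$, of a square matrix with determinant $\phi=\prod_{v'\ne v}\varphi_{v'}^{m_{v'}}$, by Lemma \ref{socle}. Its order is
$$[R_v:\phi R_v]^{m_v}=\prod_{v'\ne v}\#\big(\Lambda_P/(\varphi_v,\varphi_{v'})\big)^{m_vm_{v'}}.$$
Induction on the number of branches finishes the proof.
\end{proof}

\subsection{The saving from one blow-up}
Each lattice $M$ at $P$ generates an $\widetilde R$-lattice, which is a direct sum of lattices at the points $P'$. We count the fibers of this map, beginning with a weight that has only one factor.

\begin{lem}\label{fiber}
Let $\widetilde M$ be an $\widetilde R$-stable lattice at $P$. Let $E'$ be the sum of some of the $E_v$, and $s$ the sum of the corresponding $m_ve_v$. For $0\le\mu\le s$ and $\tau\ge0$,
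$$\sum_{\widetilde RM=\widetilde M}[\widetilde M\cap E':M\cap E']^{-\mu}\le(4n+4)^{2(e-1)}q^{\psi},$$
where $\psi$ may be taken to be either of
$$\tfrac12(n-\mu)^2,\qquad\tfrac12n^2-\mu n-(\tau-\tfrac32)\mu s+\tfrac16\mu^2\tau^3.$$
\end{lem}

\begin{proof}
Put $T=e-1$ and $M_j=\mm^jM$. By \eqref{stable}, $M_T=\varpi^T\widetilde M$ does not depend on $M$. Put
$$r_j=r(M_j),\quad d_j=r_j-r_{j-1},\quad a_j=\dim_\kappa\frac{M_j\cap E'}{M_{j+1}\cap E'},\quad y_j=s-a_j,$$
where $r_{-1}=0$. Then $r_T=n$ and $d_j\ge0$. Also $a_j\le\min(r_j,s)$, by Lemma \ref{socle} applied in $E'$. Comparing both lattices with $M_T\cap E'$ gives
$$[\widetilde M\cap E':M\cap E']=q^{y_0+\cdots+y_{T-1}}.$$
There are at most $(n+1)^{2T}$ sequences $(r_j,a_j)_{j<T}$. Fix one.

\emph{Recovering $M$ from $M_T$.} Given $M_{j+1}$, the lattice $M_j$ is determined by the subspace $W=M_j/M_{j+1}$ of $W'=(M_{j+1}:\mm)/M_{j+1}$. Let $U\subset W'$ be the image of $(M_{j+1}:\mm)\cap E'$, and $b=\dim U$. By Lemma \ref{socle}, $\dim W'=r_{j+1}$ and $b\le s$. We have $\dim W=r_j$ and $\dim(W\cap U)=a_j$, so $b-a_j\le\min(d_{j+1},y_j)$.

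To specify $W$, choose $W\cap U$, then the image of $W$ in $W'/U$, then a lift of that image. A Grassmannian of dimension $c$ has at most $4q^c$ points. So the number of choices is at most $16$ times $q$ to the power
$$a_j(b-a_j)+(r_j-a_j)d_{j+1}\le r_jd_{j+1}-a_j(d_{j+1}-y_j)_+.$$
Now $\sum_{j<T}r_jd_{j+1}=\frac12(n^2-\sum_{j\le T}d_j^2)$. Our fixed sequence therefore contributes at most $16^Tq^{\frac12n^2-\Sigma}$ to the sum, where
\begin{equation}\label{saving}
\Sigma=\tfrac12d_0^2+\sum_{j=1}^T\Big(\tfrac12d_j^2+\mu y_{j-1}+a_{j-1}(d_j-y_{j-1})_+\Big).
\end{equation}

\emph{Bounding $\Sigma$ from below.} Put $u_j=\min(r_j,s)-\min(r_{j-1},s)$, so that $0\le u_j\le d_j$ and $\sum u_j=s$. We claim that for $j\ge1$ the $j$th term of \eqref{saving} is at least
$$\tfrac12u_j^2+\mu(d_j-u_j)+\mu(s-r_{j-1})_+.$$
Drop the indices, and recall that $y\ge(s-r)_+$. The claim is clear if $u=d$. Otherwise $u=(s-r)_+\le y$, and the claimed bound equals $\frac12u^2+\mu d$. This is clear if $y\ge d$. If $y<d$, then $a=s-y\ge\mu-y$ gives
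$$\tfrac12d^2+\mu y+a(d-y)\ge\mu d+\tfrac12d^2-y(d-y)\ge\mu d+\tfrac12y^2,$$
which proves the claim.

Also $\frac12d_0^2\ge\frac12u_0^2+\mu(d_0-u_0)$, because either $u_0=d_0$ or $u_0=s\ge\mu$. Since $\sum_{j\ge1}(s-r_{j-1})_+=\sum ju_j$, we conclude that
$$\Sigma\ge\mu(n-s)+\sum_{j=0}^T\big(\tfrac12u_j^2+\mu ju_j\big).$$
As $\frac12u_0^2\ge\mu u_0-\frac12\mu^2$, the last sum is at least $\mu s-\frac12\mu^2$. This gives the first value of $\psi$. The second follows by summing the inequalities
$$\tfrac12u_j^2+\mu(j+\tfrac12)u_j=\int_j^{j+1}\big(\tfrac12u_j^2+\mu tu_j\big)dt\ge\mu\tau u_j-\frac{\mu^2}{2}\int_j^{j+1}(\tau-t)_+^2\,dt.\qedhere$$
\end{proof}

We measure the saving by the concave, non-decreasing function
$$\Theta(x)=1+\min\big(1,\tfrac52x^{3/4}\big)\qquad(x\ge0).$$

\begin{prop}\label{oneblowup}
Suppose that $e\ge2$, and that $\alpha_v\ge m_v\Theta(m_v/n)^{-1/2}$ for all $v\in P$. Then, with an absolute implied constant,
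$$\log Z_P\le\delta_P(\alpha)+O\big(n^{-3/4}\delta_P(m)\big)+\sum_{P'}\log Z_{P'}.$$
\end{prop}

\begin{proof}
Put $\sigma=n^{-2}\sum m_v^2e_v$ and $m^*=\max_{v\in P}m_v$. Then
\begin{equation}\label{sigma}
\delta_P(m)=\tfrac12(1-\sigma)n^2\log q,\qquad1\le e-1\le n-m^*\le(1-\sigma)n.
\end{equation}

Let $\mu=(m^*-2)_+$, and suppose for now that $\mu>0$. If $\widetilde M=\widetilde RM$, then $\wt(M)/\wt(\widetilde M)$ is the product of the $\mu$ factors $[\widetilde M\cap E_{\ge t}:M\cap E_{\ge t}]^{-1}$, $3\le t\le m^*$. Apply H\"older's inequality to the sum over a fiber, and then Lemma \ref{fiber} to each factor. Each of the resulting values of $s$ is at least $m^*$, and their sum is
$$S=\sum_{v\in P}(m_v-2)_+m_ve_v=\sigma n^2+O(n).$$
We obtain $Z_P\le(4n+4)^{2(e-1)}q^\psi\prod Z_{P'}$, with $\psi$ as in that lemma but with $\mu s$ replaced by $S$. Take $\tau=\sqrt{2S}/\mu$, and note that $\mu n+\frac{2\sqrt2}{3}S^{3/2}/\mu\ge1.94\,n^{1/2}S^{3/4}$. So we may take
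$$\psi=\min\Big(\tfrac12(n-\mu)^2,\ \tfrac12n^2-1.94\,n^{1/2}S^{3/4}+\tfrac32S\Big).$$
If $\mu=0$ then $S=0$, and the same bound comes directly from Lemma \ref{fiber}.

By \eqref{sigma}, the logarithm of $(4n+4)^{2(e-1)}$ is absorbed by the error term. We claim that
\begin{equation}\label{psi}
\psi\log q\le\big(\Theta(\sigma)^{-1}+O(n^{-3/4})\big)\delta_P(m).
\end{equation}
If $\sigma\ge\frac12$, then $\Theta(\sigma)=2$, and \eqref{psi} follows from $n-\mu\le(1-\sigma)n+2$ and \eqref{sigma}. If $\sigma<\frac12$, put $y=\sigma^{1/4}<0.85$. Then $\psi\le\frac12n^2(1-3.88y^3+3y^4)+O(n^{5/4})$, and
$$(1-3.88y^3+3y^4)(1+\tfrac52y^3)=1-y^4+y^3\big(Q(y)-1.38\big),$$
where $Q(y)=4y-9.7y^3+7.5y^4$. The function $Q$ is concave on $[0,97/150]$, with $Q(0.6)=1.2768$ and $Q'(0.6)=0.004$. So $Q<1.28$ on that interval. Beyond it $Q$ is convex, and $Q(0.85)<1.36$. This proves \eqref{psi}.

It remains to see that $\delta_P(m)/\Theta(\sigma)\le\delta_P(\alpha)$. List the numbers $m_v/n$, each repeated $e_v$ times, as $x_1,\ldots,x_e$. Choose a random pair $j\ne k$ with probability $x_jx_k/(1-\sigma)$. Since $\sum x_j^3\ge\sigma^2$, we have $\mathbb{E}x_j=\mathbb{E}x_k=(\sigma-\sum x_j^3)/(1-\sigma)\le\sigma$. Two applications of Jensen's inequality give
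$$\frac{\delta_P(\alpha)}{\delta_P(m)}\ge\mathbb{E}\big[\Theta(x_j)^{-1/2}\Theta(x_k)^{-1/2}\big]\ge\exp\big(-\mathbb{E}\log\Theta(x_j)\big)\ge\frac1{\Theta(\sigma)}.\qedhere$$
\end{proof}

\subsection{Summing over all points}
Put $\nu=0.54$ if $p=2$, and $\nu=1$ otherwise.

\begin{lem}\label{multiplicity}
At every point, $n\le\nu N$.
\end{lem}

\begin{proof}
Multiplicities do not increase under blowing up. So it suffices to show that the multiplicity $c$ of $C_i$ at a point $P\in X$ is at most $\nu\deg f_i$. If $\xi\in\Lambda\cap\mm^j$ is non-zero in $K_i$, the places through $P$ contribute at least $q^{jc}$ to its norm. Taking $\xi$ to be the residue characteristic $\ell$ gives $c\le\deg f_i$.

The same choice gives $c\le\frac12\deg f_i$ if $q>\ell$, if $\ell\in\mm^2$, or if $P$ is moved by the involution $F\leftrightarrow V$, which preserves $C_i$. Suppose that $p=2$ and that none of these holds. Then $F-V\in\mm$, the prime $\ell$ is odd, and $2$ is a square modulo $\ell$. So $\ell\ge7$. If $K_i$ is CM, the choice $\xi=F-V$ gives $7^c\le(2\sqrt2)^{\deg f_i}$, so $c\le0.54\deg f_i$. If $\pi_i=\pm\sqrt2$, then $C_i$ is regular and $c\le1$.
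\end{proof}

From now on we set
$$\alpha_i=m_i\,\Theta\Big(\frac{m_i}{\nu N}\Big)^{-1/2}.$$

\begin{prop}\label{finite}
$\log Z\le\Delta(\alpha)+o(g^2)$.
\end{prop}

\begin{proof}
Keep blowing up any point with $e\ge2$ and $n\ge\sqrt g$. The process stops, by \eqref{noether} and \eqref{sigma}. By Lemma \ref{multiplicity}, Proposition \ref{oneblowup} applies at each step. Its error terms add up to $O(g^{-3/8}\Delta(m))$.

At a remaining point with $e\ge2$, every $m_v$ is less than $\sqrt g$, so $\Delta_P(m)=(1+o(1))\Delta_P(\alpha)$. Here we use $Z_P\le\#\cX_P$ and Lemma \ref{unweighted}. Adding up by means of \eqref{noether}, we get
$$\log Z\le\Delta(\alpha)+(\epsilon+o(1))\Delta(m)+C_\epsilon\,\omega,$$
where $\omega$ is the number of singular branches on $X$. Such a branch above $\ell$ contributes at least $\log\ell$ to $\Delta(m)$, and at most $N$ places lie above each prime. Hence
\begin{equation}\label{omega}
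\omega\le NY+\Delta(m)/\log Y\qquad\text{for every }Y\ge2.
\end{equation}
Since $\Delta(m)=O(g^2)$, this gives $\omega=o(g^2)$. As $\epsilon$ is arbitrary, we are done.
\end{proof}

\section{Bounding the size of an isogeny class}

\subsection{The archimedean estimate}
We bound the sum in Lemma \ref{discriminant} by smoothing point masses, a device familiar from equidistribution theory \cite{FRL}. Each point gets its own scale.

\begin{lem}\label{energy}
For any numbers $t_z>0$,
$$\sum_{z\ne z'}\alpha_z\alpha_{z'}\log|z-z'|\le\Big(\sum_z\alpha_z\Big)\Big(\sum_z\alpha_zt_z\Big)-\sum_z\alpha_z^2\log(2t_z).$$
\end{lem}

\begin{proof}
Expanding the logarithm,
$$\sum_{z,z'}\alpha_z\alpha_{z'}\log\big|1-\mathrm{e}^{-t_z-t_{z'}}z\overline{z'}\big|=-\sum_{k\ge1}\frac1k\Big|\sum_z\alpha_z\mathrm{e}^{-kt_z}z^k\Big|^2\le0.$$
For $|u|=1$ we have $\mathrm{e}^{t}|1-\mathrm{e}^{-t}u|^2=|1-u|^2+4\sinh^2(t/2)$. So the logarithm on the left is at least $\log|z-z'|-\frac12(t_z+t_{z'})$ if $z\ne z'$, and at least $\log(2t_z)-t_z$ if $z=z'$.
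\end{proof}

Put $\lambda=\log p$. Put $\rho=2$ if $p=2$, and $\rho=\sqrt3$ otherwise. Then $D_i\ge\rho^{\deg f_i}$. In degree at least $4$ this follows from Minkowski's bound. In degree $2$ it holds because $\QQ(\sqrt{-3})$ has no element of norm $2$. Define
$$b(x,t)=\Big(1+\frac{2t}{\lambda}\Big)^2+\frac{4x}{\lambda}\log\frac1{2\rho t},\qquad\beta(x)=\frac{\min_{t>0}b(x,t)}{\Theta(x/\nu)}.$$
Finally put $x_z=m_z/N$. These numbers lie in $(0,\frac12]$ and add up to $1$.

\begin{prop}\label{master}
$\displaystyle\log\sum_{A\in\cI}\Reg(A)\le\frac{g^2\log p}{2}\sum_zx_z\beta(x_z)+o(g^2).$
\end{prop}

\begin{proof}
By Propositions \ref{reduction} and \ref{finite}, the left side is at most $\Delta(\alpha)+\frac12\sum\log D_i+o(g^2)$. We have $\alpha_i^2\ge1-o(1)$ uniformly, and $\sum\log D_i=O(g^2)$. Therefore
$$\sum_i(\alpha_i^2-1)\log D_i\ge\sum_z\alpha_z^2\log\rho-o(g^2).$$
By Lemmas \ref{discriminant} and \ref{energy}, our bound is, up to $o(g^2)$, at most
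$$\frac\lambda8\Big(\sum_z\alpha_z\Big)\Big(\sum_z\alpha_z\Big(1+\frac{4t_z}{\lambda}\Big)\Big)+\frac12\sum_z\alpha_z^2\log\frac1{2\rho t_z}.$$
The product of the two sums is at most $(\sum\alpha_z(1+2t_z/\lambda))^2$. By Cauchy--Schwarz, this is at most $\sum\alpha_z^2(1+2t_z/\lambda)^2/x_z$. Since $\alpha_z^2=N^2x_z^2/\Theta(x_z/\nu)$, the whole expression is at most
$$\frac{\lambda N^2}{8}\sum_z\frac{x_z\,b(x_z,t_z)}{\Theta(x_z/\nu)}.$$
Now choose each $t_z$ optimally.
\end{proof}

\begin{lem}\label{beta}
Let $0<x\le\frac12$.
\begin{itemize}
\item[(1)] If $p\ge11$, then $\beta(x)\le1$.
\item[(2)] For every $p$, we have $\beta(x)\le\frac32$, and $\beta(x)\le1+o(1)$ as $x\to0$.
\end{itemize}
\end{lem}

\begin{proof}
(1) Here $\lambda>2.39$, so $1+x/\lambda<1.21<\log(2\sqrt3)$. Hence
$$b(x,x)-1=\frac{4x}{\lambda}\Big(1+\frac x\lambda+\log\frac1{2\sqrt3\,x}\Big)\le\frac4\lambda\,x\log\frac1x.$$
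Now $x\log(1/x)\le\min(1,4x^{3/4})/\mathrm{e}$ and $16/(\mathrm{e}\lambda)<\frac52$. So $b(x,x)\le\Theta(x)$.

(2) If $\Theta(x/\nu)=2$, take $t=1/(2\rho)$. Then $b(x,t)\le(1+1/(2\log2))^2<3$. Otherwise $x/\nu<1$, and we take $t=\lambda/9$. Then $b(x,t)\le\frac32+cx$, where $c=\frac4\lambda\log\frac{9}{2\rho\lambda}$. We have $c<6.8$ for $p=2$ and $c<3.2$ for $p\ge3$. Thus $c\nu<\frac{15}{4}$, and
$$b(x,t)\le\tfrac32+\tfrac{15}{4}(x/\nu)^{3/4}=\tfrac32\Theta(x/\nu).$$
The last assertion holds because $b(x,x)\to1$.
\end{proof}

\subsection{Conclusion}
Regulators of number fields are bounded below by a positive absolute constant \cite{Skoruppa}, so $\Reg(A)\ge\exp(-O(g))$. The upper bounds in Theorem \ref{largest} now follow from Proposition \ref{master} and Lemma \ref{beta}.

A monic integer polynomial of degree $2k$ whose roots have absolute value $\sqrt p$ is determined by its first $k$ power sums and the sign of its constant term. As in \cite[\S2]{LT}, the number of such polynomials is therefore at most
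\begin{equation}\label{weil}
2(4k+1)^kp^{k(k+1)/4}.
\end{equation}

For Theorem \ref{total}, write the Frobenius polynomial as a product of two parts. The first collects the factors with $m_i\le\sqrt g$; let $2k$ be its degree. The second has at most $2\sqrt g$ distinct roots, so there are $\exp(O(g))$ possibilities for it. By \eqref{weil}, Proposition \ref{master} and Lemma \ref{beta}(2), the isogeny classes with a given $k$ contribute at most $p$ to the power
$$\frac{k^2}{4}+\frac g2\Big(k+\frac32(g-k)\Big)+o(g^2)=\frac34g^2-\frac{k(g-k)}{4}+o(g^2).$$
Summing over $0\le k\le g$ proves the upper bounds in Theorem \ref{total}.

For Theorem \ref{smallfactors}, apply \eqref{weil} to each simple factor. This gives at most $p^{(\frac\theta4+o(1))g^2}$ isogeny classes of the first kind. In a supersingular class each $z$ is a root of unity of order $O(g^2)$, so there are $\exp(O(g\log g))$ such classes. Both upper bounds follow on multiplying by $I(p,g)$.

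\section{Lower bounds}

\subsection{A very large supersingular isogeny class}
The lattices below are in the spirit of the semimodule parametrization of de Jong and Oort \cite{dJO}.

\begin{prop}\label{supersingular}
For every $p$, the isogeny class with Frobenius polynomial $x^{2g}+p^g$ contains at least $p^{g^2/2-O(g^{3/2})}$ abelian varieties with pairwise non-isomorphic Dieudonn\'e modules.
\end{prop}

\begin{proof}
The roots are distinct and non-real. So the class exists, and its Dieudonn\'e modules are the lattices in the algebra $\QQ_p[F]/(F^{2g}+p^g)$ that are stable under $F$ and $V$. Put $u=F/V$, so that $u^g=-1$ and $V^2=p/u$. The order $\mathcal S=\ZZ_p[u,V]$ contains $F$, and $\mathcal S/V\mathcal S$ has the $\FF_p$-basis $1,u,\ldots,u^{g-1}$.

Let $w=\lfloor\sqrt g\rfloor$. Consider the monomials $V^ju^{iw+k}$ with $0\le i,j,k<w$. Call one \emph{leading} if $k\le j$, and \emph{free} if $k>j\ge1$. There are $w\binom{w-1}{2}$ free monomials. For each $0\le i<w$ choose
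$$\phi_i=u^{iw}+\big(\text{a combination of free monomials with coefficients in }\{0,\ldots,p-1\}\big),$$
and put $M_\phi=V^w\mathcal S+\sum_i\Lambda\phi_i$.

The module $M_\phi/V^w\mathcal S$ has $w$ generators and is killed by $(F,V)^w$. So its length is at most $w\binom{w+1}{2}$, which is the number of leading monomials. For the $V$-adic filtration of $\mathcal S$, each leading monomial is the initial term of an element $F^kV^{j-k}\phi_i$. The associated graded of $M_\phi/V^w\mathcal S$ is therefore exactly the span of the leading monomials. If $\phi_i\ne\phi_i'$, the initial term of $\phi_i-\phi_i'$ is a non-zero combination of free monomials, so $M_\phi\ne M_{\phi'}$. We thus have $p^{w^2\binom{w-1}{2}}$ distinct lattices.

An isomorphism $M_\phi\to M_{\phi'}$ is multiplication by an element $\xi$ of the algebra. Since $\phi_0$ is a unit of $\mathcal S$, each of our lattices generates $\mathcal S$, and so $\xi\in\mathcal S^\times$. The lattice $\xi M_\phi$ depends only on $\xi$ modulo $V^w$. Hence each isomorphism class contains at most $p^{gw}$ of our lattices.
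\end{proof}

This completes the proof of Theorem \ref{largest}, and of the supersingular count in Theorem \ref{smallfactors}. For the other lower bound in that theorem, fix an integer $k$ with $\prod_{\ell\mid k}(1-1/\ell)\le\theta/4$. Let $g'$ be the largest multiple of $k$ not exceeding $g$. The roots of $x^{2g'}+p^{g'}$ lie in $\QQ(\sqrt p,\zeta_{4g'})$, which has degree at most $2\theta g$. Now apply Proposition \ref{supersingular} in dimension $g'$, and multiply by the $(g-g')$th power of an ordinary elliptic curve. The products are distinguished by the local-local parts of their Dieudonn\'e modules.

\subsection{The weighted count}
We finish the proof of Theorem \ref{total} using two known results. Lee \cite[Theorem 4.5]{Lee} shows that for each $\epsilon>0$ there are $p^{(\frac14+o(1))g^2}$ irreducible Frobenius polynomials $f$ of degree $2g$ with $|\disc f|\ge p^{(2-\epsilon)g^2}$. Stark \cite[Theorem 1]{Stark} shows that for a number field $K$ of degree $d$, the residue of $\zeta_K$ at $1$ is $\gg(d\cdot d!\,D_K^{1/d})^{-1}$, with an absolute constant.

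Take such an $f$, with root $\pi$, and put $K=\QQ(\pi)$ and $R=\ZZ[\pi,\overline\pi]$. Stark's bound gives $h_K\Reg_K\ge D_K^{1/2}\exp(-O(g\log g))$. Here $\Gamma^1$ is trivial, so \eqref{contribution} gives
$$\sum_{A\in\cI}\Reg(A)=h_K\Reg_K\cdot\#\cX_L\ge h_K\Reg_K\cdot[\widehat O^\times:\widehat R^\times].$$
Comparing additive volumes, and noting that $[O:R]$ has $O(g^2)$ prime factors,
$$[\widehat O^\times:\widehat R^\times]\ge[O:R]\prod_{\ell\mid[O:R]}(1-1/\ell)^{2g}\ge[O:R]\exp(-O(g\log g)).$$
By Lemma \ref{discriminant}, $[O:R]^2D_K=p^{-g(g-1)}|\disc f|\ge p^{(1-\epsilon)g^2}$. Each of these isogeny classes therefore contributes at least $p^{(\frac{1-\epsilon}{2}-o(1))g^2}$. Summing over $f$ and letting $\epsilon\to0$ proves the lower bound in Theorem \ref{total}.

\section{Speculation}\label{speculation}

For a typical Weil number $\pi$ of degree $2g$, one expects the real subfield of $\QQ(\pi)$ to have discriminant about $p^{g^2/2}$ and small class number. Its regulator would then be about $p^{g^2/4}$, which is also roughly the number of such $\pi$. This suggests the following.

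\begin{conj}\label{regulators}
As $d\to\infty$, the sum of $1/\Reg_{\QQ(\pi)}$ over the Weil $p$-numbers $\pi$ of degree $d$ is at most $\exp(o(d^2))$.
\end{conj}

\begin{prop}
For $p\ge11$, Conjecture \ref{regulators} implies that $B(p,g)=p^{(\frac12+o(1))g^2}$.
\end{prop}

\begin{proof}
By Proposition \ref{master} and Lemma \ref{beta}(1), we have unconditionally
$$\#\cI\le p^{(\frac12+o(1))g^2}\prod_i\Reg_{K_i}^{-1}.$$
There are $\exp(O(g))$ choices for the degrees and multiplicities of the $f_i$. For each choice and each $\epsilon>0$, the conjecture bounds the sum of $\prod\Reg_{K_i}^{-1}$ by
$$\prod_i\exp\big(\epsilon(\deg f_i)^2+O_\epsilon(1)\big)\le\exp\big(4\epsilon g^2+O_\epsilon(g)\big).$$
The lower bound is Proposition \ref{supersingular}.
\end{proof}

Some input of this kind is necessary. By Theorem \ref{total}, a bound $B(p,g)\le p^{(\frac34-c)g^2}$ with $c>0$ would force the average of $\Reg(A)$ to be at least $p^{(c-o(1))g^2}$. The analogous problem for indefinite binary forms is to save a power by removing the regulator from Siegel's average. Hooley \cite{Hooley} conjectured the answer, and as far as we know no such saving has been proved.

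\end{document}
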